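\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tP}{\tilde P}
\newcommand{\tR}{\tilde R}
\newcommand{\tPi}{\tilde\Pi}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{The exact posterior limit of the mixing measure in Dirichlet and Pitman--Yor process mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limit of the posterior of a Dirichlet or Pitman--Yor process mixture when the data come from a mixture with $K$ components. After rescaling by $\sqrt n$, the posterior of the mixing measure converges in the total variation topology to a Gaussian likelihood tilt of an explicit infinite-dimensional measure, and the normalized marginal likelihood converges with it. In particular, the mass beyond the $K$-th stick and the $L^1$-Wasserstein error are of exact order $n^{-1/2}$. The result holds for all values of the prior parameters, for regular location kernels with possibly unbounded locations, and for a class of analytic kernels that need not be strongly identifiable. For the Dirichlet process the number of clusters is asymptotically normal with mean and variance $\frac{\alpha}{2}\log n$, which is also the sharp threshold for truncation. With discount $\sigma>0$ it is of order $n^{\sigma/2}$. With a Gamma prior on $\alpha$, the number of superfluous clusters has a negative binomial limit, so the number of clusters remains inconsistent.
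\end{abstract}

\section{Introduction}

A mixture model assigns to each observation the density
\[
Pf(x)=\int f(x\mid\theta)\,P(\dd\theta).
\]
When the aim is to describe subpopulations or to cluster the data, the target is the mixing measure $P$ rather than $Pf$. The usual nonparametric priors generate $P=\sum_{k\ge1}w_k\delta_{\theta_k}$ with infinitely many atoms. It is then natural to ask what the posterior does with these atoms when only $K<\infty$ of them are needed.

Ascolani \cite{Asc} recently addressed this question for the Dirichlet process with concentration $\alpha$, a smooth location kernel and a compact parameter space. He proved that a posteriori $\sum_{k>K}w_k$ and the Wasserstein error are at most $n^{-1/2+\delta}$, for every $\delta>0$. For large $\alpha$ he also showed that the number of clusters lies between two multiples of $\log n$. He left open the Pitman--Yor process, other kernels, a random $\alpha$, and the need for $\alpha$ to be large. We replace his bounds with a limit theorem and treat these four questions.

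\subsection*{Main results}

Let the true mixing measure $P^*$ have $K$ atoms in $\R^D$, and let the prior be a Pitman--Yor process with discount $\sigma\in[0,1)$ and concentration $\alpha>-\sigma$. The case $\sigma=0$ is the Dirichlet process. Our main result, Theorem \ref{thm:limit}, is a Bernstein--von Mises theorem with a non-Gaussian, infinite-dimensional limit. It implies that, for \emph{every} sequence $M_n\to\infty$,
\[
\Pi\Big(\frac{1}{M_n\sqrt n}\le\sum_{k>K}w_k\le\frac{M_n}{\sqrt n}\ \Big|\ X_{1:n}\Big)\to1
\]
in probability. The same two-sided bound holds for $W_1(P,P^*)$. Thus the factor $n^\delta$ in \cite{Asc} disappears and the resulting rate cannot be improved. For $\sigma>0$ this proves, in sharp form, the conjecture made in \cite{Asc}.

The limit theorem also determines the behaviour of the number of clusters $K_n$. A posteriori,
\[
\frac{K_n-\frac\alpha2\log n}{\sqrt{\frac\alpha2\log n}}\Rightarrow N(0,1)\quad(\sigma=0),
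\qquad\qquad K_n\asymp n^{\sigma/2}\quad(\sigma>0),
\]
with no restriction on $\alpha$. The prior growth rates are $\alpha\log n$ and $n^\sigma$. The posterior rates are those of the prior at sample size $\sqrt n$, because only about $\sqrt n$ observations fall outside the $K$ main clusters. Finally, if $\sigma=0$ and $\alpha$ has a Gamma prior with shape $\nu$, then
\[
\Pi(K_n=K\mid X_{1:n})\to2^{-(\nu+K-1)}.
\]

\subsection*{Structure of the paper}

Section \ref{sec:setting} gives the model, the assumptions and the prior estimate on which everything rests (Theorem \ref{thm:prior}). Section \ref{sec:main} contains the limit theorem and its consequences, Section \ref{sec:trunc} deals with truncation, and Section \ref{sec:disc} describes what remains open. Theorem \ref{thm:prior} is proved in Section \ref{sec:proof} and the other results in the Appendix.

\subsection{Related works}

Wasserstein contraction for Dirichlet process mixtures goes back to \cite{Ngu}, where the rates for smooth kernels are logarithmic. Near-polynomial rates for local features of a discrete mixing measure, sharp in the minimax sense, are obtained in \cite{NLBH}. Our results are pointwise in $P^*$ and do not conflict with such lower bounds. Nearly parametric pointwise rates are known for overfitted finite mixtures \cite{RM} and for mixtures of finite mixtures \cite{GHN}. Weak limits of the maximum likelihood estimator in finite mixtures are derived in \cite{LPRH}.

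The closest works are \cite{Asc} and \cite{HRR}. For the Dirichlet process, \cite{HRR} bounds the marginal likelihood ratio above by $n^{-(DK+K-1)/2-t}$ for some $t>0$, and \cite{Asc} bounds it below by a multiple of $n^{-(DK+K-1+\alpha)/2}$. We show that the latter is the exact order. We take from \cite{Asc} the decomposition into the first $K$ sticks and an independent remainder. The argument there goes through a density contraction rate, which carries logarithmic factors, and an inverse inequality for location mixtures \cite{GvH}. We use neither.

Inconsistency of $K_n$ for fixed $\alpha$ is due to \cite{MH}; see also \cite{YXHJ}. In \cite{ALRZ} a prior on $\alpha$ is shown to restore consistency for well separated, compactly supported kernels that jump at the boundary of their support. Theorem \ref{thm:hyper} shows that this fails for regular kernels, including the Gaussian.

Several ingredients are classical. Bounding the numerator of the posterior on the acceptance region of a test goes back to \cite{Sch}. Gamma-type limits for finitely many boundary parameters appear in \cite{BG}. Analytic geometry is the basic tool for marginal likelihoods of finite-dimensional singular models \cite{Wat}.

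\section{General setting}\label{sec:setting}

\subsection{The Pitman--Yor process}

For $\sigma\in[0,1)$ and $\alpha>-\sigma$, the law $\Pi=\mathrm{PY}(\sigma,\alpha,P_0)$ of $P=\sum_kw_k\delta_{\theta_k}$ is defined by
\[
w_k=v_k\prod_{j<k}(1-v_j),\qquad v_k\sim\mathrm{Beta}(1-\sigma,\alpha+k\sigma),\qquad\theta_k\sim P_0,
\]
with all $v_k,\theta_k$ independent. Unless stated otherwise, $P$ carries its stick-breaking labels. Given $P$, the allocations $c_1,\dots,c_n$ are i.i.d.\ with $\Pr(c_i=k)=w_k$, and $X_i\sim f(\cdot\mid\theta_{c_i})$ independently. The number of distinct $c_i$ is $K_n$. We write $\Pi(\cdot\mid X_{1:n})$ for the joint posterior of $(P,c_{1:n})$. Set
\[
p=K(D+1),\qquad\gamma=\alpha+K\sigma,\qquad\lambda=p-1+\gamma,\qquad R_j=\sum_{k>j}w_k .
\]
The remainder $\tP=R_K^{-1}\sum_{k>K}w_k\delta_{\theta_k}$ is independent of the first $K$ sticks and has law $\tPi=\mathrm{PY}(\sigma,\gamma,P_0)$. Its weights, atoms and tail sums are denoted by $\tilde w_j$, $\tilde\theta_j$ and $\tR_j$. A change of variables shows that $(w_1,\dots,w_K)$ has density
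\begin{equation}\label{eq:dens}
B_K\,R_K^{\gamma-1}\prod_{k=1}^Kw_k^{-1-\sigma}\ \prod_{k=1}^K\frac{w_k}{R_{k-1}},\qquad B_K=\prod_{k=1}^K\mathrm B(1-\sigma,\alpha+k\sigma)^{-1}.
\end{equation}
Here $\mathrm B$ is the Beta function, and $B_K=\alpha^K$ if $\sigma=0$.

Given the unlabelled measure $P$, the labels list its atoms in size-biased order \cite{Pit96}. So the last product in \eqref{eq:dens} is the conditional probability that $K$ given atoms come first, in a given order. Write $u=(w_k,\theta_k)_{k\le K}\in\R^p$ and $G_u=\sum_{k\le K}w_k\delta_{\theta_k}$, and let $p_0$ be the density of $P_0$. Dividing \eqref{eq:dens} by that product gives, for $F\ge0$,
\begin{equation}\label{eq:palm}
\E\sum_uF(u,\tP_u)=B_K\iint F(u,\tP)\,R^{\gamma-1}\prod_{k=1}^Kw_k^{-1-\sigma}p_0(\theta_k)\,\dd u\,\tPi(\dd\tP).
\end{equation}
The sum is over ordered $K$-tuples $u$ of distinct weighted atoms of $P$, with $R=1-\sum_{k\le K}w_k>0$ and $P=G_u+R\tP_u$.

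\subsection{Assumptions}

The kernel $f_\theta=f(\cdot\mid\theta)$ is a jointly measurable probability density with respect to a $\sigma$-finite measure $\dd x$ on a Euclidean space. The parameter $\theta$ ranges over a connected open set $\Omega\subset\R^D$. A \emph{feature} is a function $\phi(\theta)=\int\psi f_\theta\,\dd x$, where $\psi$ is bounded, measurable and possibly vector valued. We write $G\phi=\int\phi\,\dd G$.

\begin{itemize}
\item[(A1)] The $X_i$ are i.i.d.\ from the law $Q$ with density $q=P^*f$. Here $P^*=G_{u^*}=\sum_{k\le K}w_k^*\delta_{\theta_k^*}$ has positive weights and distinct atoms in $\Omega$.
\item[(A2)] $P_0$ has a bounded Lebesgue density $p_0$ on $\Omega$, which is continuous and positive at each $\theta_k^*$.
\item[(B1)] The map $\theta\mapsto f_\theta/q\in L^2(Q)$ is differentiable at each $\theta_k^*$, with derivative $\dot f_k/q$. Let $Y(\theta)=\|f_\theta/q\|_{L^2(Q)}\ge1$, with $Y(\theta)=\infty$ if $f_\theta\,\dd x\not\ll Q$. Then $\int\log Y\,\dd P_0<\infty$ if $\sigma=0$, and $\int Y^\sigma\dd P_0<\infty$ if $\sigma>0$.
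\item[(B2)] One of the following holds.
\begin{itemize}
\item[(i)] \emph{Location kernel.} $\Omega=\R^D$, $f_\theta(x)=f(x-\theta)$ is a Lebesgue density, and $p_0(\theta)\le C(1+\|\theta\|)^{-D-\delta}$ for some $C,\delta>0$.
\item[(ii)] \emph{Analytic kernel.} The support $\Theta$ of $P_0$ is a compact subset of $\Omega$. On the space $\mathcal F$ of real-analytic scalar features, evaluations at distinct points of $\Omega$ are linearly independent. So are the $p$ functionals $\phi\mapsto\phi(\theta_k^*)$ and $\phi\mapsto\partial_d\phi(\theta_k^*)$, for $k\le K$ and $d\le D$.
\end{itemize}
\end{itemize}

These four assumptions are in force throughout. The two independence conditions in (ii) express identifiability of finite mixtures and nonsingularity of the Fisher information at $P^*$.

\begin{remark}
The following models are covered.
\begin{enumerate}
\item The setting of \cite{Asc}, with the true atoms interior to the parameter set, as the proofs there require. Its conditions on $\nabla\log f$ give an envelope in $L^2(Q)$ for $f_\theta/q$ and $\nabla_\theta f_\theta/q$ over compact sets. Hence (B1) holds for every $\sigma$.
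\item The Dirichlet process mixture with Gaussian location kernel and Gaussian $P_0$, since there $\log Y(\theta)\le C(1+\|\theta\|^2)$.
\item Gaussian location-scale kernels, $\theta=(\mu,\Sigma)$, with $\Theta$ compact and such that each $\Sigma$ in $\Theta$ satisfies $\Sigma\prec2\Sigma_k^*$ for some $k$. This condition makes $Y$ bounded. For (ii), use the features $\exp(it\cdot\mu-t^\top\Sigma t/2)$. Along a generic line in $t$, a linear relation among these functions and their $\theta$-derivatives is a relation among exponentials with distinct exponents and polynomial coefficients, so it is trivial. This family is not strongly identifiable \cite{HN}.
\end{enumerate}
\end{remark}

\subsection{The main technical result}

For a permutation $\tau\in\mathcal S_K$ let $u_\tau=(w_{\tau(k)},\theta_{\tau(k)})_{k\le K}$. The distance of the first $K$ sticks from the truth is
\[
\rho(P)=\min_{\tau\in\mathcal S_K}\|u_\tau-u^*\|.
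\]
Note that $R_K\le\sqrt K\rho(P)$. By \eqref{eq:dens}, $\Pi(\rho\le\eps)$ is of order $\eps^\lambda$ for small $\eps$. The next theorem says that every other way of imitating $P^*$ is less likely under the prior, even if only finitely many linear functionals have to be matched.

\begin{theorem}\label{thm:prior}
There are a feature $\phi$ and constants $C<\infty$ and $\eta\in(0,1)$ such that, for all $\eps,t>0$,
\[
\Pi\big(\|P\phi-P^*\phi\|\le\eps,\ \rho(P)>t\big)\le C\eps^\lambda\big\{(1\wedge\eps/t)^\eta+\eps^\eta\big\}.
\]
\end{theorem}

Since $\phi$ is finite-dimensional, a single test based on a sample mean converts this into a posterior bound. No entropy estimate is involved, which is why no logarithm is lost.

\section{Main results on the posterior in the latent space}\label{sec:main}

We say that a statement holds \emph{with high posterior probability} if its posterior probability tends to one in $Q^{(\infty)}$-probability. Convergence \emph{in posterior probability} is defined in the same way.

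\subsection{The limit of the mixing measure}

Let $\tau$ attain the minimum in $\rho(P)$. Define the local parameter $h=(\tau,a,b,\tP)$ by
\[
a_k=\sqrt n\,(w_{\tau(k)}-w_k^*),\qquad b_k=\sqrt n\,(\theta_{\tau(k)}-\theta_k^*),\qquad s=-\sum_{k\le K}a_k=\sqrt n\,R_K .
\]
It determines $P$, which we then write as $P_{n,h}$. On the set of all $h$ with $s>0$, consider the $\sigma$-finite measure
\[
\Lambda(\dd h)=\omega(\tau)\,s^{\gamma-1}\,\dd a\,\dd b\,\tPi(\dd\tP),\qquad\omega(\tau)=\prod_{k\le K}\frac{w_k^*}{\sum_{l:\tau(l)\ge\tau(k)}w_l^*}.
\]
To each $h$ we attach the score
\[
g_h=\frac1q\Big\{\sum_{k\le K}a_kf_{\theta_k^*}+\sum_{k\le K}w_k^*\,b_k\cdot\dot f_k+s\,\tP f\Big\}.
\]
It belongs to $L^2(Q)$ for $\Lambda$-almost every $h$, as shown in the Appendix. Let $\mathbb W$ be a jointly measurable isonormal Gaussian process on $L^2(Q)$, and put
\[
\xi(h)=B^*\exp\big\{\mathbb W(g_h)-\tfrac12\|g_h\|_{L^2(Q)}^2\big\},\qquad B^*=B_K\prod_{k\le K}p_0(\theta_k^*)(w_k^*)^{-1-\sigma}.
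\]
Finally, let $L_n(P)=\prod_{i\le n}Pf(X_i)/q(X_i)$, and let $\varpi_n$ be the posterior density of $h$ with respect to $\Lambda$.

\begin{theorem}\label{thm:limit}
Almost surely $Z=\int\xi\,\dd\Lambda\in(0,\infty)$. Moreover, under $Q^{(\infty)}$,
\[
\Big(n^{\lambda/2}\int L_n(P)\,\Pi(\dd P),\ \varpi_n\Big)\Rightarrow\big(Z,\ \xi/Z\big)\qquad\text{in }\R\times L^1(\Lambda).
\]
\end{theorem}

For $\sigma=0$, the image of $s^{\alpha-1}\dd s\,\tPi(\dd\tP)$ under $(s,\tP)\mapsto s\tP$ is, up to a constant, the infinite-dimensional Lebesgue measure of \cite{TVY}. It plays the role that the flat prior has in the classical Bernstein--von Mises theorem.

\begin{corollary}\label{cor:rate}
Let $M_n\to\infty$. With high posterior probability,
\[
\rho(P)\le\frac{M_n}{\sqrt n}\qquad\text{and}\qquad\frac1{M_n\sqrt n}\le\sum_{k>K}w_k\le\frac{M_n}{\sqrt n}.
\]
If $r\ge1$ and $\int\|\theta\|^r\dd P_0<\infty$, the $L^r$-Wasserstein distance satisfies, with high posterior probability,
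\[
M_n^{-1}\le n^{1/(2r)}\,W_r(P,P^*)\le M_n .
\]
\end{corollary}

\subsection{The phase transition}

By Corollary \ref{cor:rate}, $K$ sticks suffice for any accuracy coarser than $n^{-1/2}$. For finer accuracies, \cite[Theorem 3]{Asc} shows that order $\log n$ sticks are needed when $\sigma=0$ and $\alpha$ is large. The condition on $\alpha$ is unnecessary, and the constant is explicit.

\begin{theorem}\label{thm:phase}
For $\delta>0$ let $N_n(\delta)=\min\{j:R_j\le n^{-1/2-\delta}\}$. In posterior probability,
\[
\frac{N_n(\delta)}{\log n}\to\alpha\delta\quad\text{if }\sigma=0,\qquad\qquad\frac{\log N_n(\delta)}{\log n}\to\frac{\sigma\delta}{1-\sigma}\quad\text{if }\sigma>0 .
\]
\end{theorem}

\subsection{Asymptotic clustering behaviour}

Suppose $\sigma>0$. The number of distinct values in a sample of size $m$ from $\tP$ is almost surely asymptotic to $S(\tP)m^\sigma$, where $S(\tP)\in(0,\infty)$ is a function of the weights \cite[Theorem 3.8 and Lemma 3.11]{Pit06}. Let $\Phi$ be the standard normal distribution function.

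\begin{theorem}\label{thm:clusters}
\begin{enumerate}
\item In posterior probability, $n^{-1/2}\#\{i:c_i>K\}-s\to0$.
\item If $\sigma=0$, then for every $\alpha>0$ and $x\in\R$, in $Q^{(\infty)}$-probability,
\[
\Pi\Big(K_n\le\tfrac\alpha2\log n+x\sqrt{\tfrac\alpha2\log n}\ \Big|\ X_{1:n}\Big)\to\Phi(x).
\]
\item If $\sigma>0$, then $n^{-\sigma/2}K_n-s^\sigma S(\tP)\to0$ in posterior probability. In particular, for every $M_n\to\infty$, we have $M_n^{-1}\le n^{-\sigma/2}K_n\le M_n$ with high posterior probability.
\end{enumerate}
\end{theorem}

\subsection{A prior on the concentration parameter}

Now let $\sigma=0$ and give $\alpha$ a prior density $\pi$. We assume that $\pi$ has finite moments of all positive orders, and that $\alpha^{1-\nu}\pi(\alpha)$ has a finite positive limit as $\alpha\downarrow0$, for some $\nu>0$. Every Gamma prior with shape $\nu$ qualifies.

\begin{theorem}\label{thm:hyper}
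Let $\nu'=\nu+K-1$. In $Q^{(\infty)}$-probability, the posterior law of $\frac\alpha2\log n$ converges weakly to $\mathrm{Gamma}(\nu',1)$, and
\[
\Pi(K_n=K+j\mid X_{1:n})\to\frac{\Gamma(\nu'+j)}{\Gamma(\nu')\,j!}\,2^{-\nu'-j},\qquad j=0,1,2,\dots
\]
\end{theorem}

The hyperprior therefore keeps the number of clusters bounded but does not make it consistent. The limit depends neither on the kernel nor on the rate of the Gamma prior.

\section{The sharp threshold for truncation}\label{sec:trunc}

Let $\sigma=0$ and fix $\alpha$. The truncated model \cite{IJ} replaces $P$ by
\[
P^{(N)}=\sum_{k\le N}w_k\delta_{\theta_k}+R_N\delta_{\theta_{N+1}} .
\]
Let $\mathrm{TV}_{n,N}$ be the total variation distance between the exact and the truncated posterior of $c_{1:n}$. In \cite[Theorem 6]{Asc} the transition is located between two multiples of $\log n$, for large $\alpha$. We locate it exactly.

\begin{theorem}\label{thm:trunc}
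Let $\alpha>0$ and $N=N_n$. In $Q^{(\infty)}$-probability, $\mathrm{TV}_{n,N}\to1$ if $\limsup N/\log n<\alpha/2$, and $\mathrm{TV}_{n,N}\to0$ if $\liminf N/\log n>\alpha/2$.
\end{theorem}

\section{Discussion}\label{sec:disc}

Three limitations remain. First, (B1) requires a finite $\chi^2$ divergence between $f_\theta$ and $q$ for $P_0$-almost every $\theta$. This excludes Gaussian location-scale priors that charge variances more than twice the largest true one. Such components can be detected at masses far below $n^{-1/2}$, so we expect different exponents there, but we have not proved this. Second, unbounded parameter spaces are covered only for location kernels. Third, $P^*$ is fixed and finitely supported. Our results say nothing about uniformity in $P^*$, infinite true mixtures or misspecified kernels.

\section{Proof of Theorem \ref{thm:prior}}\label{sec:proof}

The proof has three parts. Many atoms of non-negligible weight make $P\phi$ too diffuse to be close to $P^*\phi$. Hence $P$ has a heavy atom near each $\theta_k^*$. Once these $K$ atoms are removed, the location of the largest remaining atom provides the extra factor $(\eps/t)^\eta$.

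\paragraph{Preliminaries.}
Write $\Delta(P)=\|P\phi-P^*\phi\|$. Appending coordinates to $\phi$ only increases $\Delta$, so we may combine the features constructed below. Constants $c,C$ may change from line to line. For $\sigma=0$, we write $C_\alpha$ for a constant bounded by a polynomial in $\alpha$; this is needed only for Theorem \ref{thm:hyper}. We use three classical results.

\begin{itemize}
\item \emph{Van der Corput's lemma} \cite[Ch.~VIII, Proposition 5]{Ste}. Let $\chi$ be smooth and supported in a ball on which some partial derivative of order $k\ge1$ of a smooth real function $F$ has modulus at least $c>0$. Then $|\int e^{iyF}\chi|\le C|y|^{-1/k}$, uniformly over such $F$ with bounded $C^{k+1}$ norm.
\item \emph{Frisch's theorem} \cite{Fri}. The ring of germs of real-analytic functions along a compact semianalytic set is Noetherian. Hence any family of such functions has a finite subfamily with the same common zeros on that set.
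\item \emph{\L ojasiewicz's inequality} \cite[Theorem 6.4]{BM}. If $F$ and $G$ are analytic near a compact semianalytic set, and $G$ vanishes at every zero of $F$ in that set, then $|G|\le C|F|^c$ on the set for some $c,C>0$.
\end{itemize}

In case (B2)(i), the Fourier transform of $f$ does not vanish on some ball around the origin. So every real trigonometric polynomial with frequencies in that ball is a feature. If $\sum_j(a_j+it\cdot b_j)e^{it\cdot\theta_j}$ vanishes for all small $t$ and the $\theta_j$ are distinct, then all coefficients vanish. Thus the two independence properties of (B2)(ii) also hold in case (i). Moreover, for every $L>0$, the law of $\theta$ modulo $L\Z^D$ under $P_0$ has a bounded density.

\begin{lemma}\label{lem:weights}
Let $\mathcal J(t)=\#\{j:w_j\ge t\}$ and $V(t)=\sum_jw_j\one\{w_j<t\}$. Fix $J\ge1$, $A>0$ and $\delta\in(0,1]$. The following bounds hold for $t\in(0,1)$.
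\begin{enumerate}
\item For some $L$, the probability that fewer than $J$ of $v_1,\dots,v_L$ exceed $t$ is at most $Ct^A$.
\item $\Pi(V(t)\ge\delta)\le Ct^A$, with $C=C_\alpha$ if $\sigma=0$.
\item If $0<\beta<\alpha$, then $\Pi(\mathcal J(t)<J)\le Ct^\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Pi(v_j\le t)\le C_jt^{1-\sigma}$, and $C_j=2+2\alpha$ works if $\sigma=0$. Point 1 follows by independence, taking $(L-J)(1-\sigma)\ge A$.

For point 2, take $L(1-\sigma)\ge A$. We may assume $Lt\le\delta/2$. Given an unlabelled $P$ with $V(t)\ge\delta$, the first $L$ size-biased picks all have weight below $t$ with probability at least $(\delta/2)^L$. That event forces $v_1,\dots,v_L<2t$. Hence
\[
\Pi(V(t)\ge\delta)\le(2/\delta)^L\prod_{j\le L}\Pi(v_j<2t).
\]

For point 3, choose $\beta'\in(\beta,\alpha)$ and define $\kappa$ by $(1-\kappa)\beta'=\beta$. Since $w_j\ge v_jR_L$ for $j\le L$, the event $\mathcal J(t)<J$ implies that $R_L<t^{1-\kappa}$ or that fewer than $J$ of $v_1,\dots,v_L$ exceed $t^\kappa$. Apply Markov's inequality with $\E R_L^{-\beta'}<\infty$ to the first event, and point 1 to the second.
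\end{proof}

\paragraph{Many atoms.}

\begin{lemma}\label{lem:many}
For every $m$ there are an analytic feature $\phi:\Omega\to\R^m$ and constants $J,C$ with the following property. If $w_1,\dots,w_J\ge t>0$ are fixed and $\theta_1,\dots,\theta_J$ are i.i.d.\ from $P_0$, then $\sum_{j\le J}w_j\phi(\theta_j)$ has a density bounded by $Ct^{-m}$.
\end{lemma}

\begin{proof}
The space of analytic features is infinite-dimensional, so we can choose $\phi$ with $1,\phi_1,\dots,\phi_m$ linearly independent. In case (i), choose $\phi$ periodic and reduce the atoms modulo the period. In both cases the law of an atom is then dominated by a multiple of a probability measure $\mu$ with a smooth density compactly supported in $\Omega$. It suffices to prove the claim for $\mu$.

For a unit vector $y$, the function $y\cdot\phi$ is analytic and non-constant on the connected set $\Omega$. So at every point it has a nonzero derivative of some positive order. Cover the product of the unit sphere and the support of $\mu$ by finitely many neighbourhoods, on each of which one such derivative is bounded away from zero. A partition of unity and van der Corput's lemma give
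\[
\Big|\int e^{iy\cdot\phi}\,\dd\mu\Big|\le C(1+\|y\|)^{-c},\qquad y\in\R^m .
\]
If $Jc>m$, the characteristic function of the sum is bounded by $C(1+t\|y\|)^{-Jc}$, whose integral is $Ct^{-m}$. Fourier inversion concludes the proof.
\end{proof}

\paragraph{Localization.}

\begin{lemma}\label{lem:local}
For every $A>0$ there are a feature $\phi$ and a compact convex set
\[
U=\{u:\ w_0\le w_k\le1,\ \|\theta_k-\theta_k^*\|\le r_0\ \text{ for all }k\le K\}\ni u^*,
\]
with $w_0,r_0>0$, such that the following hold.
\begin{enumerate}
\item An analytic subvector $\phi'$ of $\phi$ satisfies $\|G_u\phi'-G_{u'}\phi'\|\ge c\|u-u'\|$ for $u,u'\in U$.
\item $\Pi(\Delta\le\eps,\text{ and no $K$-tuple of weighted atoms of $P$ lies in }U)\le C\eps^A$ for all $\eps>0$.
\end{enumerate}
If $\sigma=0$, then $\phi$ and $U$ do not depend on $\alpha$, and $C=C_\alpha$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:many} with $m\ge2A$, include the resulting feature in $\phi$, and set $w_0=\min_kw_k^*/(2J)$.

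Let $\phi':\Omega\to\R^p$ be an analytic feature whose coordinates are dual to the $p$ functionals in (B2)(ii). On $U$, the derivative of $u\mapsto G_u\phi'$ differs by $O(r_0)$ from a diagonal matrix with entries in $[w_0,1]$. Integrating along a segment proves point 1 for small $r_0$. We also take $r_0$ so small that the closed balls of radius $r_0$ around the $\theta_k^*$ are disjoint and contained in the support of $P_0$.

Let $\mathcal C$ be the set of measures $G$ with at most $J$ atoms and mass at most one such that, for some $k$, the open ball of radius $r_0$ around $\theta_k^*$ has $G$-mass at most $w_k^*/2$. In case (ii) we require $G$ to be supported in $\Theta$. The set $\mathcal C$ is vaguely compact and does not contain $P^*$.

Each $G\in\mathcal C$ is separated from $P^*$ by a feature whose integral is vaguely continuous. In case (ii), use an analytic feature. In case (i), we have $Gf\ne P^*f$, so we can use a continuous compactly supported $\psi$; the corresponding feature is continuous and vanishes at infinity. By compactness there are a feature $\phi''$ and $\delta\in(0,1)$ such that
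\[
\|G\phi''-P^*\phi''\|>\delta\,(1+\sup\|\phi''\|)\qquad\text{for all }G\in\mathcal C .
\]
Include $\phi'$ and $\phi''$ in $\phi$. We may assume $\eps<\delta$. Put $t=\sqrt\eps$ and consider three cases.

If $\mathcal J(t)\ge J$, condition on the weights and on all locations except those of the $J$ largest atoms. By Lemma \ref{lem:many}, the event $\Delta\le\eps$ has conditional probability at most $C(\eps/t)^m\le C\eps^A$.

The event $V(t)\ge\delta$ has probability at most $C\eps^A$, by Lemma \ref{lem:weights}.

In the remaining case, let $G$ be the part of $P$ made of the atoms of weight at least $t$. If $\Delta\le\eps$, the choice of $\phi''$ shows that $G\notin\mathcal C$. Each of the $K$ balls then contains an atom of weight at least $w_0$, which gives a tuple in $U$.
\end{proof}

From now on $\phi$ contains the feature of Lemma \ref{lem:local}. By point 1 there is $C_1$ such that, for every $u\in U$, $R\ge0$ and probability measure $\tP$,
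\begin{equation}\label{eq:close}
\|G_u\phi+R\tP\phi-P^*\phi\|\le\eps\quad\Longrightarrow\quad\|u-u^*\|\le C_1(\eps+R).
\end{equation}

\paragraph{One additional atom.}

\begin{lemma}\label{lem:one}
After enlarging $\phi$, there are $\beta_0\in(0,1/2)$ and $C$ such that, for all $y$, $w\in(0,1]$ and $\eps>0$,
\[
P_0\big\{\vartheta:\ \|G_u\phi+w\phi(\vartheta)-y\|\le\eps\text{ for some }u\in U\big\}\le C(\eps/w)^{\beta_0}.
\]
\end{lemma}

\begin{proof}
We may assume $\eps\le w$. Call $(u,\vartheta)$ a solution if it satisfies the inequality.

\emph{Case (i).} Choose $L$ so large that all trigonometric polynomials with frequencies in $(2\pi/L)\{-K-1,\dots,K+1\}^D$ are features, and include a basis of them in $\phi$. Fix a solution $(u_0,\vartheta_0)$, let $S_0$ be the support of $G_{u_0}+w\delta_{\vartheta_0}$, and put
\[
\chi(\vartheta)=\prod_{z\in S_0}\sum_{d\le D}\sin^2\big(\pi(\vartheta_d-z_d)/L\big).
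\]
This function is nonnegative and vanishes on $S_0$. It is a combination of the coordinates of $\phi$ with uniformly bounded coefficients. So every solution $(u,\vartheta)$ satisfies
\[
w\chi(\vartheta)\le(G_u+w\delta_\vartheta)\chi-(G_{u_0}+w\delta_{\vartheta_0})\chi\le C\eps .
\]
Thus $\vartheta$ lies within $C(\eps/w)^{1/(2K+2)}$ of $S_0+L\Z^D$, and the claim follows.

\emph{Case (ii).} Let $\Theta'\subset\Omega$ be a finite union of closed balls containing $\Theta$. Apply Frisch's theorem to the functions
\[
(a,\vartheta)\mapsto\sum_{j\le2p+2}a_j\varphi(\vartheta_j),\qquad\varphi\in\mathcal F,
\]
on the product of the unit sphere and $(\Theta')^{2p+2}$. This gives an analytic feature that maps any $2p+2$ distinct points of $\Theta'$ to linearly independent vectors. Append $\phi'$ to it. For the rest of this proof, $\phi$ denotes the resulting analytic feature, and $\Psi(u)=G_u\phi$.

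Let $(u_i,\vartheta_i)$, $0\le i\le p+1$, be solutions with $\vartheta_i\in\Theta'$. By Lemma \ref{lem:local}, $u_i=u_0+wz_i$ with $\|z_i\|\le C_2$, for a fixed constant $C_2$. The vectors
\[
F_i=\int_0^1\Psi'(u_0+xwz_i)\,z_i\,\dd x+\phi(\vartheta_i)-\phi(\vartheta_0),\qquad1\le i\le p+1,
\]
satisfy $wF_i=\Psi(u_i)+w\phi(\vartheta_i)-\Psi(u_0)-w\phi(\vartheta_0)$. Hence $\|F_i\|\le2\eps/w$.

Regard $F=\sum_i\|F_i\|^2$ as a function of $(w,u_0,z,\vartheta)$. It is analytic near the compact semianalytic set
\[
\{0\le w\le1,\ \ u_0\in U,\ \ u_0+wz_i\in U,\ \ \|z_i\|\le C_2,\ \ \vartheta_i\in\Theta'\}.
\]
We claim that two of the $\vartheta_i$ coincide at every zero of $F$ in this set.
\begin{itemize}
\item If $w>0$, the measures $G_{u_i}+w\delta_{\vartheta_i}$ have the same integral of $\phi$, and any two of them have at most $2K+2$ atoms together. So they are all equal. Their common support contains every $\vartheta_i$ and has at most $K+1<p+2$ points.
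\item If $w=0$, the $p+1$ vectors $\phi(\vartheta_i)-\phi(\vartheta_0)$ lie in the range of $\Psi'(u_0)$, which has dimension at most $p$. They are therefore linearly dependent, so the $\vartheta_i$ are not distinct.
\end{itemize}
\L ojasiewicz's inequality now gives $\prod_{i<j}\|\vartheta_i-\vartheta_j\|^2\le CF^c$. Consequently, among any $p+2$ solutions, two have their $\vartheta$ within $C(\eps/w)^{c'}$ of each other, for some $c'>0$. The set in the statement is thus covered, within $\Theta$, by $p+1$ balls of this radius. Since $p_0$ is bounded, the claim follows.
\end{proof}

\begin{lemma}\label{lem:rest}
For $R\in(0,1]$ and $\eps>0$, let
\[
\Xi(\eps,R)=\tPi\big(\|G_u\phi+R\tP\phi-P^*\phi\|\le\eps\text{ for some }u\in U\big).
\]
\begin{enumerate}
\item If $\sigma=0$, then $\Xi(\eps,R)\le C_\alpha(1\wedge\eps/R)^{\beta_0}$ for the feature of Lemma \ref{lem:one}.
\item For every $\sigma$, after a further enlargement of $\phi$, we have $\Xi(\eps,R)\le C(1\wedge\eps/R)^{\gamma+\eta}$ for some $\eta\in(0,1)$.
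\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $x=\eps/R<1$. Let $E$ be the event defining $\Xi$. Apply Lemma \ref{lem:one} to the location of the largest atom of $\tP$, conditionally on everything else. This gives
\begin{equation}\label{eq:gain}
\tPi(E\mid\tilde w)\le C(x/\tilde w_{\max})^{\beta_0}.
\end{equation}
If $\sigma=0$, then $\E\tilde w_{\max}^{-\beta_0}\le\E\tilde w_1^{-\beta_0}\le C(1+\alpha)$, which proves point 1.

For point 2, choose $\kappa\in(0,1\wedge\gamma)$ so small that
\[
\beta_0/2+(1-\kappa)(\gamma-\kappa)>\gamma,
\]
and put $t=x^{1-\kappa}$. Choose $m$ with $\kappa m-p\ge\gamma+1$. Let $\hat\phi$ and $J$ be given by Lemma \ref{lem:many}, and append $\hat\phi$ to $\phi$. Let $\tilde{\mathcal J}$ be the function $\mathcal J$ computed for $\tP$.

By \eqref{eq:close}, on $E$ the vector $\tP\hat\phi$ lies within $x$ of the set
\[
\big\{(P^*\hat\phi-G_u\hat\phi)/R:\ u\in U,\ \|u-u^*\|\le2C_1R\big\}.
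\]
This set is the image of a bounded subset of $\R^p$ under a Lipschitz map, with bounds independent of $R$. Its $x$-neighbourhood therefore has volume at most $Cx^{m-p}$. Lemma \ref{lem:many} yields
\[
\tPi\big(E,\ \tilde{\mathcal J}(t)\ge J\big)\le Cx^{m-p}t^{-m}\le Cx^{\gamma+1}.
\]
On the other hand, \eqref{eq:gain} and Lemma \ref{lem:weights}, applied to $\mathrm{PY}(\sigma,\gamma,P_0)$, give
\begin{align*}
\tPi\big(E,\ \tilde{\mathcal J}(t)<J\big)&\le Cx^{\beta_0/2}\,\tPi\big(\tilde{\mathcal J}(t)<J\big)+\tPi(\tilde w_{\max}<\sqrt x)\\
&\le Cx^{\beta_0/2+(1-\kappa)(\gamma-\kappa)}+Cx^{\gamma+1}.
\end{align*}
All three exponents exceed $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prior}]
The claim is trivial for $\eps\ge1$, so let $\eps<1$. For $r\ge0$, put
\[
\mathcal B(\eps,r)=\{R_K>r\}\cup\{\rho>C_1(\eps+r)\}.
\]
This event has probability one when $r=0$. We first show that
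\begin{equation}\label{eq:master}
\Pi\big(\Delta\le\eps,\ \mathcal B(\eps,r)\big)\le C\eps^A+CB_K\,\eps^{p-1}\int_0^1R^{\gamma-1}\,\Xi(\eps,R)\,\big(\one\{R>r\}+R\big)\,\dd R .
\end{equation}

By Lemma \ref{lem:local}, at the cost of the first term we may assume that $P=G_u+R\tP_u$ for some tuple $u\in U$. Suppose that this tuple consists of the first $K$ sticks, in some order. Then $R=R_K$, and $\rho\le C_1(\eps+R)$ by \eqref{eq:close}. So $\mathcal B(\eps,r)$ implies $R>r$. Given the unlabelled $P$, the probability that the tuple does not consist of the first $K$ sticks is at most $KR/w_0$, by size-biased sampling.

We now sum over tuples and apply \eqref{eq:palm} with
\[
F(u,\tP)=\one\{u\in U,\ \|G_u\phi+R\tP\phi-P^*\phi\|\le\eps\}\,\big(\one\{R>r\}+KR/w_0\big).
\]
The product in \eqref{eq:palm} is bounded on $U$. Use $R$ as one of the $p$ coordinates of $u$. For fixed $R$ and $\tP$, the admissible $u$ form a set of diameter at most $C\eps$, by Lemma \ref{lem:local}. Its $(p-1)$-dimensional volume is thus at most $C\eps^{p-1}$, and it is nonempty with $\tPi$-probability at most $\Xi(\eps,R)$. This proves \eqref{eq:master}.

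Take $A=\lambda+1$ and insert point 2 of Lemma \ref{lem:rest}. The part of the integral with the factor $R$ is at most $C\eps^{\gamma+\eta}$. If $t\ge2C_1\eps$, take $r=t/(2C_1)$. Then $\{\rho>t\}\subset\mathcal B(\eps,r)$, and the part with the indicator is at most $C\eps^\gamma(\eps/t)^\eta$. If $t<2C_1\eps$, take $r=0$, and that part is at most $C\eps^\gamma$. Since $\lambda=p-1+\gamma$, the theorem follows.
\end{proof}

\appendix
\section{Proofs}

\subsection{Proof of Theorem \ref{thm:limit}}

Let $|h|=\|(a,b)\|=\sqrt n\rho(P)$ and $H_M=\{|h|\le M\}$. Then $\Lambda(H_M)<\infty$. Define $\xi_n(h)$ as $n^{\lambda/2}L_n(P_{n,h})$ times the prior density of $h$ with respect to $\Lambda$, and as zero outside the range of $h$. It suffices to show that $\xi\in L^1(\Lambda)$ almost surely and that $\xi_n\Rightarrow\xi$ in $L^1(\Lambda)$. Indeed $\xi>0$, so the theorem then follows by the continuous mapping theorem.

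\paragraph{First step: the tails.}
Let $\phi=\int\psi f_\theta\,\dd x$ contain the feature of Theorem \ref{thm:prior}, and let
\[
\mathcal A_n=\Big\{\Big\|n^{-1/2}\sum_{i\le n}\big(\psi(X_i)-Q\psi\big)\Big\|\le T\Big\}.
\]
Chebyshev's inequality gives $Q^{(n)}(\mathcal A_n^c)\le C/T^2$. Under the density $Pf$, the mean of $\psi$ is $P\phi$. If $\sqrt n\Delta(P)\ge2T$, then $\mathcal A_n$ requires the sample mean to deviate from $P\phi$ by at least $\Delta(P)/2$. Hoeffding's inequality therefore yields, for every $P$,
\begin{equation}\label{eq:hoef}
\E_Q[\one_{\mathcal A_n}L_n(P)]\le C_Te^{-cn\Delta(P)^2}.
\end{equation}
By Fubini's theorem, for every event $\mathcal B$,
\begin{equation}\label{eq:first}
\E_Q\Big[\one_{\mathcal A_n}\int_{\mathcal B}L_n\,\dd\Pi\Big]\le C_T\int_0^\infty ze^{-cz^2}\,\Pi\big(\mathcal B,\ \Delta\le z/\sqrt n\big)\,\dd z .
\end{equation}
Take $\mathcal B=\{\rho>M/\sqrt n\}$. By Theorem \ref{thm:prior}, the right side is at most $C_Tn^{-\lambda/2}(M^{-\eta}+n^{-\eta/2})$. Hence, for every $x>0$,
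\begin{equation}\label{eq:tail}
\lim_{M\to\infty}\limsup_{n\to\infty}Q^{(n)}\Big(\int_{H_M^c}\xi_n\,\dd\Lambda>x\Big)=0 .
\end{equation}

\paragraph{Second step: fixed $h$.}
We check that $\tP Y<\infty$ almost surely. If $\sigma=0$, then
\begin{equation}\label{eq:PY}
\tP Y\le\sum_{j\ge1}\tR_{j-1}Y(\tilde\theta_j)<\infty,
\end{equation}
because $\tR_j$ decays geometrically and $\log Y(\tilde\theta_j)=o(j)$ by (B1). If $\sigma>0$, the one-atom version of \eqref{eq:palm} gives
\begin{align*}
\E\sum_j1\wedge\tilde w_jY(\tilde\theta_j)&=C\iint(1\wedge wY)\,w^{-1-\sigma}(1-w)^{\gamma+\sigma-1}\,\dd w\,\dd P_0\\
&\le C\int Y^\sigma\,\dd P_0<\infty .
\end{align*}
So for almost every $h$, by (B1), the centred functions $g_{n,h}=\sqrt n(P_{n,h}f/q-1)$ converge to $g_h$ in $L^2(Q)$. This convergence implies that $\max_i|g_{n,h}(X_i)|/\sqrt n\to0$ and $n^{-1}\sum_ig_{n,h}(X_i)^2\to\|g_h\|^2$ in probability. Expanding the logarithm, we obtain
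\begin{equation}\label{eq:lan}
\log L_n(P_{n,h})=n^{-1/2}\sum_{i\le n}g_h(X_i)-\tfrac12\|g_h\|^2+o_Q(1).
\end{equation}
Thus the finite-dimensional laws of $L_n(h):=L_n(P_{n,h})$ converge to those of $L(h):=\xi(h)/B^*$. These variables are nonnegative, the limit has mean one, and so does $L_n(h)$. Hence $(L_n(h))_n$ is uniformly integrable, and
\begin{equation}\label{eq:L1}
\E_Q|L_n(h)-L_n(h')|\to\E|L(h)-L(h')|\le2\wedge\|g_h-g_{h'}\|.
\end{equation}
The last bound is Pinsker's inequality for two Gaussian shifts.

\paragraph{Third step: convergence in $L^1$.}
By \eqref{eq:dens} and (A2), $\xi_n=(B^*+o(1))L_n$ uniformly on $H_M$. Fix $\delta>0$. Since $L^2(Q)$ is separable, there is a measurable map $\iota:H_M\to H_M$ with finitely many values, at each of which \eqref{eq:lan} holds, such that
\[
\int_{H_M}2\wedge\|g_h-g_{\iota(h)}\|\,\Lambda(\dd h)\le\delta .
\]
By \eqref{eq:L1} and bounded convergence, $\limsup_n\E_Q\int_{H_M}|L_n-L_n\circ\iota|\,\dd\Lambda\le\delta$. The same bound holds for $L$. Moreover $L_n\circ\iota\Rightarrow L\circ\iota$, by finite-dimensional convergence. The approximation theorem \cite[Theorem 3.2]{Bil} gives $\xi_n\one_{H_M}\Rightarrow\xi\one_{H_M}$ in $L^1(\Lambda)$.

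For $M'>M$, the portmanteau theorem now yields
\[
\Pr\Big(\int_{H_{M'}\setminus H_M}\xi\,\dd\Lambda>x\Big)\le\liminf_nQ^{(n)}\Big(\int_{H_M^c}\xi_n\,\dd\Lambda>x\Big).
\]
Let $M'\to\infty$ and then $M\to\infty$. By \eqref{eq:tail}, $\xi$ is almost surely integrable. A second application of the approximation theorem, again using \eqref{eq:tail}, gives $\xi_n\Rightarrow\xi$. \qed

\subsection{Proofs of Corollary \ref{cor:rate} and Theorem \ref{thm:phase}}

The following lemma transfers statements from the prior to the posterior.

\begin{lemma}\label{lem:transfer}
Let $E_n$ be events determined by $(P,c_{1:n})$, and let $e_n(h)$ be the prior probability of $E_n$ given $P=P_{n,h}$. If $\int_{H_M}e_n\,\dd\Lambda\to0$ for every $M$, then $\Pi(E_n\mid X_{1:n})\to0$ in probability. This applies in particular if $e_n(h)\to0$ for almost every $h$.
\end{lemma}

\begin{proof}
We have $\E_Q[L_n(P)\Pi(E_n\mid P,X_{1:n})]\le\Pi(E_n\mid P)$. So the $Q$-expectation of
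\[
\int_{H_M}\xi_n(h)\,\Pi(E_n\mid h,X_{1:n})\,\Lambda(\dd h)
\]
is at most $C\int_{H_M}e_n\,\dd\Lambda\to0$. Conclude with \eqref{eq:tail} and $\int\xi_n\,\dd\Lambda\Rightarrow Z>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rate}]
For fixed $h$, the quantities $\sqrt n\rho=|h|$ and $\sqrt nR_K=s$ are positive constants. So the first two claims follow from Lemma \ref{lem:transfer}.

Let $S^*$ be the support of $P^*$. Every coupling must move the remainder to $S^*$. Conversely, we can couple $\theta_{\tau(k)}$ with $\theta_k^*$ as far as their weights allow, and couple the rest arbitrarily. For fixed $h$ and large $n$, these observations give
\[
s\int\mathrm{dist}(\theta,S^*)^r\,\tP(\dd\theta)\le\sqrt n\,W_r^r(P_{n,h},P^*)\le C\Big(|h|+|h|^r+s\int(1+\|\theta\|^r)\,\tP(\dd\theta)\Big).
\]
Both bounds are positive and finite for almost every $h$. Apply Lemma \ref{lem:transfer} again.
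\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
For fixed $h$ and large $n$, we have $N_n(\delta)=K+\min\{j:\tR_j\le n^{-\delta}/s\}$. The variable $-\log\tR_j$ is a sum of $j$ independent terms.

If $\sigma=0$, these terms are exponential with mean $1/\alpha$, so $-j^{-1}\log\tR_j\to1/\alpha$ almost surely. If $\sigma>0$, the $i$-th term is minus the logarithm of a $\mathrm{Beta}(\gamma+i\sigma,1-\sigma)$ variable. It has mean $(1-\sigma)/(\sigma i)+O(i^{-2})$ and variance $O(i^{-2})$. So $-\log\tR_j/\log j\to(1-\sigma)/\sigma$ almost surely.

In both cases the stated limit holds for almost every $h$, and Lemma \ref{lem:transfer} applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:clusters}}

Given $h$, the number $n'$ of indices with $c_i>K$ is binomial with mean $y=s\sqrt n$. These indices form a sample of size $n'$ from $\tP$. Let $K_n'$ be the number of its distinct values, so that $0\le K_n-K_n'\le K$. Since $n'/\sqrt n\to s$ in probability, points 1 and 3 follow from Lemma \ref{lem:transfer} and the definition of $S(\tP)$.

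Now let $\sigma=0$. Under $\tPi$, the count $\mathcal N(y)=\#\{j\ge1:\tR_j\ge1/y\}$ is a Poisson process of rate $\alpha$ in the time $\log y\ge0$. Fix $s$ and average over $\tP$ and the allocations.

The expected number of observations allocated beyond the first $\mathcal N(y)+1$ sticks of $\tP$ is at most one. Hence $\E(K_n'-\mathcal N(y))_+\le2$. Also,
\[
\E K_n'=\E\sum_{i=0}^{n'-1}\frac{\alpha}{\alpha+i}\ge\alpha\log y-O(1)=\E\mathcal N(y)-O(1),
\]
because $\Pr(n'<y/2)\le4/y$. Together these give $\E|K_n'-\mathcal N(y)|=O(1)$. In addition, $\E|\mathcal N(y)-\mathcal N(\sqrt n)|=\alpha|\log s|$ for large $n$. By Lemma \ref{lem:transfer}, with high posterior probability,
\[
|K_n-\mathcal N(\sqrt n)|\le(\log n)^{1/4}.
\]

It remains to prove the central limit theorem for $\mathcal N(\sqrt n)$ under the posterior. Under $\tPi$, this variable is Poisson with mean $\frac\alpha2\log n$. Let $I_n$ be the indicator that its standardization is at most $x$. Conditioning on finitely many sticks of $\tP$ changes $\mathcal N(\sqrt n)$ by $O_P(1)$. Therefore
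\[
\int\varpi\,(I_n-\Phi(x))\,\dd\Lambda\to0
\]
for every $\varpi\in L^1(\Lambda)$ that depends on $\tP$ through finitely many sticks and atoms. Such $\varpi$ are dense, and the linear functionals above have norm at most one. So the convergence holds for every $\varpi$, uniformly on compact subsets of $L^1(\Lambda)$. The sequence $\varpi_n$ is tight by Theorem \ref{thm:limit}, which completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:hyper}}

Let $\Pi_\alpha$ and $\tPi_\alpha$ denote the laws for a given $\alpha$. Put
\[
\ell=\tfrac12\log n,\qquad r_n=\frac1{\sqrt n\,\log n},\qquad z_n=n^{-(p-1)/2}\ell^{-\nu'}.
\]
We compare the unnormalized posterior $L_n(P)\,\Pi_\alpha(\dd P)\,\pi(\alpha)\,\dd\alpha$ with $z_n$.

\paragraph{First step: localization.}
Let $\mathcal B_{n,M}=\{R_K>r_n\}\cup\{\rho>M/\sqrt n\}$, with $M>2C_1$. We use \eqref{eq:master} with $A=p+1$ and point 1 of Lemma \ref{lem:rest}. Then the feature does not depend on $\alpha$, and the constants are of type $C_\alpha$. With $\alpha'=\alpha\wedge(\beta_0/2)$ and $\eps<1$, splitting the integral at $R=\eps$ gives
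\[
\Pi_\alpha\big(\Delta\le\eps,\ \mathcal B(\eps,r)\big)\le C_\alpha\eps^{p+1}+C_\alpha\alpha^K\eps^{p-1+\alpha'}\Big\{1+\min\Big(\frac1{\alpha'},\ \log_+\frac\eps r\Big)\Big\}.
\]
Let $\eps=z/\sqrt n$. If $z\le M/C_1-1$, take $r=r_n$, so that $\mathcal B_{n,M}\subset\mathcal B(\eps,r)$. Otherwise take $r=0$. The assumptions on $\pi$ give
\[
\int C_\alpha\alpha^Ke^{-\alpha'\ell}\pi(\alpha)\,\dd\alpha=O(\ell^{-\nu'-1}),\qquad\int C_\alpha\frac{\alpha^K}{\alpha'}e^{-\alpha'\ell}\pi(\alpha)\,\dd\alpha=O(\ell^{-\nu'}).
\]
Insert these bounds in \eqref{eq:first}, where the range $z\ge\sqrt n$ contributes $O(e^{-cn})$. The expected unnormalized mass of $\mathcal B_{n,M}$, on $\mathcal A_n$, is then at most
\begin{equation}\label{eq:hypertail}
C_T\,z_n\Big\{\frac{\log\log n}{\log n}+\int_{M/C_1-1}^\infty(1+z)^{p+1}e^{-cz^2}\,\dd z\Big\}.
\end{equation}

\paragraph{Second step: the likelihood ignores the remainder.}
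Let $h'=(\tau,a_1,\dots,a_{K-1},b)$ and
\[
\mathcal G=\{R_K\le r_n,\ \|(a_1,\dots,a_{K-1},b)\|\le M\}\supset\mathcal B_{n,M}^c .
\]
Let $\mu_n$ be the probability law of $(\alpha,R_K,\tP)$ proportional to
\[
\alpha^KR^{\alpha-1}\one\{R\le r_n\}\,\pi(\alpha)\,\dd\alpha\,\dd R\,\tPi_\alpha(\dd\tP).
\]
Its normalizing constant is $\int\alpha^{K-1}r_n^\alpha\pi(\alpha)\,\dd\alpha\sim c\,\ell^{-\nu'}$. Under $\mu_n$, we have $\alpha\ell\Rightarrow\mathrm{Gamma}(\nu',1)$. By \eqref{eq:dens}, the joint prior on $\mathcal G$ equals
\[
(c'+o(1))\,z_n\,\omega(\tau)\,\dd h'\otimes\mu_n
\]
uniformly, for some $c'>0$.

The series in \eqref{eq:PY} is stochastically increasing in $\alpha$, so $\tP Y$ is tight under $\mu_n$. Hence $\sqrt nR_K\tP Y\le(\log n)^{-1/2}$ with $\mu_n$-probability tending to one. Let $P^0_{n,h'}$ be the $K$-atom probability measure with coordinates $h'$ and $R_K=0$. Fix $h'$. Along any sequence with $\sqrt nR_K\tP Y\to0$, the measures $P$ and $P^0_{n,h'}$ have the same expansion \eqref{eq:lan}. By uniform integrability, $\E_Q|L_n(P)-L_n(P^0_{n,h'})|\to0$.

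By bounded convergence, the unnormalized posterior on $\mathcal G$, divided by $z_n$, is therefore within $o_Q(1)$ in total variation of the product measure
\[
c'\,\omega(\tau)\,L_n(P^0_{n,h'})\,\dd h'\otimes\mu_n .
\]
The mass of this measure increases with $M$. For fixed $M$ it converges in law to a positive variable, by the third step of the proof of Theorem \ref{thm:limit}. Combining this with \eqref{eq:hypertail}, and letting $M\to\infty$ and then $T\to\infty$, we obtain two conclusions.
\begin{itemize}
\item The posterior law of $(\alpha,R_K,\tP)$ is within $o_Q(1)$ of $\mu_n$ in total variation. This proves the claim about $\alpha$.
\item As in Lemma \ref{lem:transfer}, an event determined by $(\alpha,P,c_{1:n})$ has vanishing posterior probability if, for every $M$, its intersection with $\mathcal G$ has prior probability $o(z_n)$.
\end{itemize}

\paragraph{Third step: counting the clusters.}
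Under $\mu_n$ and given $\alpha$, the points $\log(r_n/R_j)$, $j\ge K$, form a Poisson process of rate $\alpha$ on $(0,\infty)$. So $\mathcal N=\#\{j\ge K:R_j\ge1/n\}$ is Poisson with mean $\alpha\log(nr_n)=\alpha\ell(1+o(1))$. Its law converges to a $\mathrm{Gamma}(\nu',1)$ mixture of Poisson laws, which is the negative binomial law in the statement.

It remains to show that $K_n=K+\mathcal N$ with high posterior probability. Given $\alpha$, the $\mu_n$-probability that some $R_j$ with $j\ge K$ lies in $[1/(n\log n),(\log n)/n]$ is at most $2\alpha\log\log n$. The probability that $v_{j+1}<1/2$ for some $j\ge K$ with $R_j\ge1/n$ is at most $\alpha\ell\,(1-2^{-\alpha})$. Both bounds tend to zero in probability, because $\alpha\ell$ is tight.

Outside these two events, and for large $n$, each of the first $K+\mathcal N$ sticks has weight at least $(\log n)/(2n)$. All the other sticks together have weight at most $1/(n\log n)$. Since $\mathcal N$ is tight, exactly the first $K+\mathcal N$ sticks are occupied, with probability tending to one. Thus $\mathcal G\cap\{K_n\ne K+\mathcal N\}$ has prior probability $o(z_n)$, and the second step concludes the proof. \qed

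\subsection{Proof of Theorem \ref{thm:trunc}}

The truncated model has at most $N+1$ clusters, so the first claim follows from Theorem \ref{thm:clusters}.

For the second claim, let $N\ge b_0\log n$ with $b_0>\alpha/2$. The two models give the same joint law to $(c_{1:n},X_{1:n})$ on the event $\{\max_ic_i\le N\}$. In the exact model, the complement has probability at most $nR_N=s\sqrt n\,\tR_{N-K}$ given $h$. This tends to zero for almost every $h$, so the complement has vanishing posterior probability by Lemma \ref{lem:transfer}.

By Theorem \ref{thm:limit}, it is now enough to show that the unnormalized truncated posterior gives mass $o_Q(n^{-\lambda/2})$ to $\{\max_ic_i=N+1\}$. By \eqref{eq:hoef} and the first inequality in the proof of Lemma \ref{lem:transfer}, the expectation of this mass on $\mathcal A_n$ is at most
\begin{equation}\label{eq:truncint}
\int\min\big\{1,\ nR_N,\ C_Te^{-cn\Delta(P^{(N)})^2}\big\}\,\Pi(\dd P).
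\end{equation}
Choose $\beta\in(0,1)$ such that $\zeta=b_0\log(1+\beta/\alpha)-\beta/2>0$. Then choose $\kappa'\in(0,1/2)$ with $(\lambda+1)\kappa'<\zeta$, and $\kappa>0$ with $2\kappa(\lambda+\eta)<\eta\kappa'$. Append to $\phi$ the feature of Lemma \ref{lem:many} with $m\ge2\lambda/\kappa$, and let $J$ be the corresponding number of atoms. We split \eqref{eq:truncint} into four regions, each taken outside the preceding ones.

\begin{enumerate}
\item The region $\Delta(P^{(N)})>n^{-1/2+\kappa}$ contributes at most $C_Te^{-cn^{2\kappa}}$.

\item Suppose $R_N>n^{-1/2+2\kappa}$. By Lemma \ref{lem:weights}, for a fixed large $L$ and outside an event of probability $O(n^{-\lambda})$, at least $J$ of $v_1,\dots,v_L$ exceed $n^{-\kappa/2}$. The corresponding weights exceed $n^{-1/2+3\kappa/2}$. By Lemma \ref{lem:many}, the event $\Delta(P^{(N)})\le n^{-1/2+\kappa}$ then has conditional probability $O(n^{-\kappa m/2})=O(n^{-\lambda})$.

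\item Outside the first two regions, $\Delta(P)\le\Delta(P^{(N)})+CR_N\le Cn^{-1/2+2\kappa}$. By Theorem \ref{thm:prior}, the part where $\rho>n^{-1/2+\kappa'}$ has probability
\[
O\big(n^{-\lambda/2+2\kappa\lambda-\eta(\kappa'-2\kappa)}\big)=o(n^{-\lambda/2}).
\]

\item The event $\rho\le n^{-1/2+\kappa'}$ has probability $O(n^{-\lambda/2+\lambda\kappa'})$, by \eqref{eq:dens}, and is independent of $\tP$. On this event,
\[
1\wedge nR_N\le C\big(n^{1/2+\kappa'}\tR_{N-K}\big)^\beta .
\]
Since $\E\tR_{N-K}^\beta=(1+\beta/\alpha)^{K-N}$, the right side has expectation $O(n^{\kappa'-\zeta})$. The contribution is $O(n^{-\lambda/2+(\lambda+1)\kappa'-\zeta})=o(n^{-\lambda/2})$.
\end{enumerate}
Thus \eqref{eq:truncint} is $o(n^{-\lambda/2})$ for every $T$. Letting $T\to\infty$ completes the proof. \qed

\begin{thebibliography}{99}\small

\bibitem{Asc} F. Ascolani. Posterior concentration and adaptation of the mixing measure in Dirichlet process mixtures. arXiv:2606.29109, 2026.

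\bibitem{ALRZ} F. Ascolani, A. Lijoi, G. Rebaudo and G. Zanella. Clustering consistency with Dirichlet process mixtures. \emph{Biometrika} 110, 2023.

\bibitem{BM} E. Bierstone and P. D. Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67, 1988.

\bibitem{Bil} P. Billingsley. \emph{Convergence of Probability Measures}, 2nd ed. Wiley, 1999.

\bibitem{BG} N. A. Bochkina and P. J. Green. The Bernstein--von Mises theorem and nonregular models. \emph{Ann. Statist.} 42, 2014.

\bibitem{Fri} J. Frisch. Points de platitude d'un morphisme d'espaces analytiques complexes. \emph{Invent. Math.} 4, 1967.

\bibitem{GvH} E. Gassiat and R. van Handel. The local geometry of finite mixtures. \emph{Trans. Amer. Math. Soc.} 366, 2014.

\bibitem{GHN} A. Guha, N. Ho and X. Nguyen. On posterior contraction of parameters and interpretability in Bayesian mixture modeling. \emph{Bernoulli} 27, 2021.

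\bibitem{HRR} A. Hairault, C. P. Robert and J. Rousseau. Evidence estimation in finite and infinite mixture models and applications. arXiv:2205.05416, 2022.

\bibitem{HN} N. Ho and X. Nguyen. Convergence rates of parameter estimation for some weakly identifiable finite mixtures. \emph{Ann. Statist.} 44, 2016.

\bibitem{IJ} H. Ishwaran and L. F. James. Gibbs sampling methods for stick-breaking priors. \emph{J. Amer. Statist. Assoc.} 96, 2001.

\bibitem{LPRH} D. Le, T. Pham, A. Rinaldo and N. Ho. Weak limits of parameter estimation in strongly identifiable mixture models. arXiv:2610.25857, 2026.

\bibitem{MH} J. W. Miller and M. T. Harrison. Inconsistency of Pitman--Yor process mixtures for the number of components. \emph{J. Mach. Learn. Res.} 15, 2014.

\bibitem{NLBH} T. Nguyen, D. Le, N. Bariletto and N. Ho. Local latent recovery in infinite Gaussian mixtures: sharp near-polynomial rates. arXiv:2612.13478, 2026.

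\bibitem{Ngu} X. Nguyen. Convergence of latent mixing measures in finite and infinite mixture models. \emph{Ann. Statist.} 41, 2013.

\bibitem{Pit96} J. Pitman. Random discrete distributions invariant under size-biased permutation. \emph{Adv. Appl. Probab.} 28, 1996.

\bibitem{Pit06} J. Pitman. \emph{Combinatorial Stochastic Processes}. Lecture Notes in Math. 1875, Springer, 2006.

\bibitem{RM} J. Rousseau and K. Mengersen. Asymptotic behaviour of the posterior distribution in overfitted mixture models. \emph{J. R. Stat. Soc. B} 73, 2011.

\bibitem{Sch} L. Schwartz. On Bayes procedures. \emph{Z. Wahrsch. Verw. Gebiete} 4, 1965.

\bibitem{Ste} E. M. Stein. \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}. Princeton University Press, 1993.

\bibitem{TVY} N. Tsilevich, A. Vershik and M. Yor. An infinite-dimensional analogue of the Lebesgue measure and distinguished properties of the gamma process. \emph{J. Funct. Anal.} 185, 2001.

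\bibitem{Wat} S. Watanabe. \emph{Algebraic Geometry and Statistical Learning Theory}. Cambridge University Press, 2009.

\bibitem{YXHJ} C.-Y. Yang, E. Xia, N. Ho and M. I. Jordan. Posterior distribution for the number of clusters in Dirichlet process mixture models. arXiv:1905.09959, 2019.

\end{thebibliography}

\end{document}
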